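\documentclass[a4paper,10pt,twoside,notitlepage]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\pn}{\partial_{\nu}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\di}{div}
\numberwithin{equation}{section}

\title{Perfect Cloaking with Uniformly Elliptic Conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimensions $n\geq 3$ perfect electrostatic cloaking does not require singular materials. Given any bounded, uniformly elliptic conductivity and any interior region with connected complement, we construct a second bounded, uniformly elliptic conductivity which has exactly the same Dirichlet-to-Neumann map and whose solutions are all constant in that region. Hence every Dirichlet-to-Neumann map is compatible with every conductivity in the region. We also show that such a cloak for the homogeneous medium cannot be isotropic.
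\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This article is concerned with the most extreme way in which the \emph{Runge approximation property} can fail for a uniformly elliptic equation, and with the consequences for the Calder\'on problem. We show that an arbitrary object becomes exactly invisible to boundary measurements when it is surrounded by a suitable bounded, uniformly elliptic medium.

Let $D_2\subset\R^n$, $n\geq3$, be a bounded Lipschitz domain, and let $D_1\Subset D_2$ be an open set for which $D_2\setminus\overline D_1$ is connected. By a \emph{conductivity} we always mean a measurable, real symmetric matrix function $A$ such that for some $K\geq1$
\begin{equation}\label{eq:ell}
K^{-1}|\xi|^2\leq A(x)\xi\cdot\xi\leq K|\xi|^2\quad\text{for a.e.\ $x$ and all $\xi\in\R^n$}.
\end{equation}
Its Dirichlet-to-Neumann map is the symmetric operator determined by
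\[
\langle\Lambda_Af,f\rangle=\min\Big\{\int_{D_2}A\nabla v\cdot\nabla v\,dx:\ v\in H^1(D_2),\ v|_{\p D_2}=f\Big\}.
\]
If $A$ and $D_1$ are Lipschitz, solutions of $\di A\nabla v=0$ in $D_1$ can be approximated by solutions in $D_2$. R\"uland and Salo \cite{RS19} estimated the cost of this approximation and used it to transfer boundary measurements to the interior. In particular, no Lipschitz medium hides $D_1$. Our main result shows that under \eqref{eq:ell} alone the global solutions may restrict to nothing but the constants, and that this may happen without leaving any trace in the measurements.

\begin{thm}\label{thm:cloak}
Let $n\geq3$ and let $D_1,D_2$ be as above. For every conductivity $A_0$ in $D_2$ there is a conductivity $A$ in $D_2$, equal to $A_0$ near $\p D_2$, such that
\begin{enumerate}
\item[(i)] $\Lambda_A=\Lambda_{A_0}$,
\item[(ii)] every solution $v\in H^1(D_2)$ of $\di A\nabla v=0$ is constant in $D_1$.
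\end{enumerate}
\end{thm}

By (ii), the values of $A$ in $D_1$ may be changed at will without affecting (i). For $A_0=I$ this is a \emph{perfect cloak}: whatever is placed in $D_1$, the body responds to all voltages exactly as the homogeneous one does. Since $A_0$ is arbitrary, nonuniqueness in the class \eqref{eq:ell} is not confined to exceptional data.

\begin{thm}\label{thm:calderon}
Let $n\geq3$ and let $\p D_2$ be connected. For any two conductivities $A_0,A_1$ and any compact set $E\subset D_2$ there is a conductivity $A$ with $A=A_1$ on $E$ and $\Lambda_A=\Lambda_{A_0}$.
\end{thm}

Both results are false for $n=2$, where $\Lambda_A$ determines $A$ up to a change of variables \cite{APL05}. Anisotropy cannot be dispensed with either.

\begin{thm}\label{thm:iso}
Let $\gamma$ be a scalar conductivity in $D_2$ with $\Lambda_\gamma=\Lambda_1$. Then doubling $\gamma$ in any ball changes the Dirichlet-to-Neumann map.
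\end{thm}

Perfect cloaks were discovered by Greenleaf, Lassas and Uhlmann \cite{GLU03}. They are obtained by blowing up a point and violate \eqref{eq:ell}; see \cite{ALP16} for the degeneracy that is needed in the plane. The uniformly elliptic designs in \cite{KSVW08,AKLL13,GL26} are approximate cloaks. Smooth anisotropic conductivities have recently been shown to be determined up to a change of variables \cite{OAI26b}, and uniqueness for scalar conductivities has been pushed below one derivative \cite{L26,CJLT26}. In the other direction, the failure of unique continuation \cite{M74} leads to counterexamples with partial data \cite{DKN20}. The result closest to ours is \cite{OAI26a}, refined in \cite{CJLT26}, which gives two distinct bounded scalar conductivities with the same full data. There both members of the pair are specially constructed, their common Dirichlet-to-Neumann map is not prescribed, and no region of arbitrary content is hidden. Theorem \ref{thm:cloak} prescribes the map and hides the region, at the price of anisotropy, which is unavoidable by Theorem \ref{thm:iso}. Our constant $K$ is large and not explicit. We do not decide whether $\Lambda_\gamma=\Lambda_1$ forces a scalar $\gamma$ to be constant.

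The proof has three parts. First, every resistor network of bounded geometry is reproduced exactly by a conductivity, and a hole can be left in it. Secondly, any conductivity $A_0$ is equivalent to such a network together with infinitely many auxiliary variables per Whitney cube, the $i$th of which is coupled with strength $\exp(-ci^{1/(n-1)})$. Thirdly, we build these couplings. The rate is critical: separate wires would need a fixed fraction of a cross-section for each dyadic range of $i$. We therefore send all variables together through stretched copies of a homogeneous ball, and use quantitative unique continuation, as in \cite{RS19}, to bound the cost. Encoding and decoding at the ends of these balls are smaller problems of the same type, and the resulting recursion closes with uniform ellipticity.

Several ingredients have precedents. The approximation of jump forms by thin wires is due to Camar-Eddine and Seppecher \cite{CS02}, and the positivity condition of Section \ref{sec:taut} is that of webs under tension \cite{BMMS19}. The idea of assembling blocks which are exact for finitely many fields appears in \cite{OAI26a}, for two fields and with a different proof. Section \ref{sec:model} borrows from exact discretizations of diffusions \cite{LS84}, localized orthogonal decompositions \cite{MP14} and optimal local bases \cite{BL11}.

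\subsection*{Organization of the article}
Section \ref{sec:taut} introduces a class of Cauchy data and realizes them approximately. Section \ref{sec:networks} makes the realization exact and extends it to networks. In Section \ref{sec:couplings} we construct couplings between infinitely many variables. Theorems \ref{thm:cloak} and \ref{thm:calderon} are proved in Section \ref{sec:cloak}, and Theorem \ref{thm:iso} in Section \ref{sec:optimal}.

\section{Approximate Realization of Cauchy Data}
\label{sec:taut}

A \emph{system} on a finite measure space $(X,\mu)$ is a pair of bounded measurable maps $f,g:X\to\R^m$, thought of as the voltages and entering currents in $m$ experiments. Finite sets carry the counting measure. We call $\int g$ the \emph{force} and $\int f\wedge g$ the \emph{torque}, and the system is \emph{balanced} if both vanish. For a bounded symmetric kernel $J$ put
\[
M_Jf(x)=\int J(x,y)(f(x)-f(y))\,d\mu(y).
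\]
Then $(f,M_Jf)$ is balanced. A system is \emph{$\kappa$-taut} if $g=M_Jf$ with $\kappa^{-1}\leq J\leq\kappa$. A point $z$ is \emph{$\kappa$-interior} for $f$ if $z=\int pf$ for a probability density $\kappa^{-1}\leq p\leq\kappa$. Both notions are preserved by affine maps of $\R^m$. With $\bar f$ the mean of $f$ we set
\[
|\lambda|_f=\|\lambda\cdot(f-\bar f)\|_{L^2},\qquad \|z\|_f=\sup\{\lambda\cdot z:|\lambda|_f\leq1\}\in[0,\infty].
\]
If $(f,e)$ is balanced, $\bar f=0$ and $\int f\otimes f=I$, a direct computation gives
\begin{equation}\label{eq:H}
e=M_Hf,\qquad H(x,y)=f(x)\cdot\Big(\int e\otimes f\Big)f(y)-e(x)\cdot f(y)-f(x)\cdot e(y).
\end{equation}
Moreover, if $\|f-\bar f\|_f\leq\kappa$, then points sufficiently close in $\|\cdot\|_f$ to a $\kappa$-interior point are $2\kappa$-interior, as one sees by adding an affine function of $f$ to the density.

\begin{lem}\label{lem:perturb}
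For each $\kappa\geq1$ there are $\epsilon,\kappa'>0$ with the following property. Let $(f,g)$ be a balanced system on a disjoint union $X=X_0\cup X_1$ with $\kappa^{-1}\leq\mu(X_0)\leq\mu(X)\leq\kappa$, and let $\bar f$ and $\|\cdot\|$ refer to $f|_{X_0}$. Assume that
\begin{enumerate}
\item[(a)] on $X_0$ one has $\|f-\bar f\|\leq\kappa$ and $\|g-M_Jf\|\leq\epsilon$, where $\kappa^{-1}\leq J\leq\kappa$ is a symmetric kernel on $X_0\times X_0$;
\item[(b)] on $X_1$ one has $\|g\|\leq\epsilon$, and the values of $f$ are $\kappa$-interior for $f|_{X_0}$.
\end{enumerate}
Then $(f,g)$ is $\kappa'$-taut, and the $\kappa$-interior points of $f|_{X_0}$ are $\kappa'$-interior for $f$.
\end{lem}

\begin{proof}
For $x\in X_1$ let $p_x$ be the density of least $L^2$ norm among those provided by (b), and let $P=\int_{X_1}p_x\,d\mu(x)$. Define a symmetric kernel $J'$ by $t\tau$ on $X_1\times X_1$, by $t(p_x(y)-\tau P(y))$ on $X_1\times X_0$, and by
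\[
J(y,y')-t\int_{X_1}p_x(y)p_x(y')\,d\mu(x)+t\tau P(y)P(y')\quad\text{on }X_0\times X_0.
\]
It is bounded below if first $\tau$ and then $t$ are small. The measures $\delta_x-p_x\mu$ annihilate $1$ and $f$, and hence $M_{J'}f$ equals $M_Jf$ on $X_0$ and $0$ on $X_1$. The remainder $e=g-M_{J'}f$ is small and $(f,e)$ is balanced. So \eqref{eq:H}, applied in the affine hull of $f$, removes it by a small change of $J'$. For the last claim add a small multiple of $1_{X_1}-P$ to the density.
\end{proof}

\begin{lem}\label{lem:glue}
If two $\kappa$-taut systems on disjoint spaces have a common $\kappa$-interior point, then their union is $\kappa'$-taut, and the $\kappa$-interior points of either system are $\kappa'$-interior for the union. Here $\kappa'$ depends only on $\kappa$.
\end{lem}

\begin{proof}
Let $q=p_1-p_2$ be the difference of the two densities for the common point. Add $-tq\otimes q$ to the direct sum of the kernels, and $\mp tq$ to the density in question, with $t>0$ small.
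\end{proof}

On the boundary of the unit cube $Q$ we use the norm $\|(f,g)\|=\sum_F(\|f\|_{C^{1,1/2}(F)}+\|g\|_{C^{1/2}(F)})$, where $F$ runs over the faces. Data $(f,g)$ with $f$ continuous are \emph{$\kappa$-admissible} if they are $\kappa$-taut for the surface measure, if $\|\lambda\cdot(f-\bar f,g)\|\leq\kappa|\lambda|_f$ for all $\lambda$, and if the values of $f$ on the $(n-2)$-skeleton are $\kappa$-interior. On a cube of side $\ell$ these conditions refer to $f(x_0+\ell\,\cdot)$ and $\ell g(x_0+\ell\,\cdot)$. By Lemma \ref{lem:perturb} and the remark before it, there are $\epsilon(\kappa)$, $\kappa'(\kappa)$ such that
\begin{equation}\label{eq:open}
\text{balanced data with $\|\lambda\cdot(f'-f,g'-g)\|\leq\epsilon|\lambda|_f$ for all $\lambda$ are $\kappa'$-admissible.}
\end{equation}
We say that $(f,g)$ is \emph{realized with constant $K$} if there are a scalar $K^{-1}\leq\gamma\leq K$ and $U\in H^1(Q,\R^m)$ with trace $f$ such that $\int_Q\gamma\nabla U\cdot\nabla\varphi=\int_{\p Q}g\varphi$ for all $\varphi\in H^1(Q)$.

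\begin{prop}\label{prop:approx}
Let $(f,g)=(F,\pn F)$ on $\p Q$ for some $F\in C_c^\infty(\R^n,\R^m)$. Assume that $(f,g)$ is taut and that $|\lambda|_f>0$ for $\lambda\neq0$. Then $(f,g)$ is a limit in $\|\cdot\|$ of realizable data.
\end{prop}

\begin{proof}
Every test function is a $C^{1,1/2}_{\rm loc}$ limit of functions which are harmonic near $\p Q$: subtract the Newtonian potential of its Laplacian restricted to a thin neighbourhood of $\p Q$, and use the $W^{2,p}$ estimate. Let $h_1,\dots,h_m$ approximate the components of $F$ in this way, and put $h_0=f_0=1$. The Cauchy data of $h$ are balanced if all $[h_k,h_l]=\int_{\p Q}(h_k\pn h_l-h_l\pn h_k)$ vanish, and these numbers tend to zero. Since $f_0,\dots,f_m$ are linearly independent, there are fixed $w_0,\dots,w_m$, harmonic near $\p Q$, with $([h_k,w_l])$ close to the identity. Subtracting from $h_l$ a small combination of $w_0,\dots,w_{l-1}$, for $l=1,\dots,m$ in turn, we make the data balanced.

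Fix such an $h$, and concentric cubes $Q'\Subset Q\Subset Q''$ so close to $Q$ that $h$ is harmonic near the closure of $Z=Q''\setminus Q'$. By Green's formula and Lemma \ref{lem:perturb} we may assume that $\pn h=M_Jh$ on $\p Q'$ with a bounded positive $J$. By interior estimates it suffices to approximate $h$ in $L^2(Z)$ by solutions for conductivities in $Q''$ which equal $1$ in $Z$.

Divide $\p Q'$ into squares $P_a$ of side $\eta$, let $P_a'$ be the concentric squares of side $\eta/2$, and let $J_{ab}=\iint_{P_a\times P_b}J$. As $n\geq3$, there are closed boxes $R_{ab}$, $a<b$, and connected Lipschitz polyhedra $T_a$ in $Q'$ with $T_a\cap\p Q'=P_a'$, all disjoint except that $T_a$ and $T_b$ meet $R_{ab}$ in opposite faces. Let $\gamma_k=1$ in $Z$ and $\gamma_k=k$ in the $T_a$. In $R_{ab}$ let $\gamma_k$ be the constant giving it the conductance $J_{ab}$, and let $\gamma_k=1/k$ elsewhere. For $v\in H^1(Z)$ with constant values $v_a$ on $P_a'$ set
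\[
\mathcal F(v)=\int_Z|\nabla v|^2+\sum_{a<b}J_{ab}|v_a-v_b|^2.
\]
Modify $h$ within distance $\eta$ of $\p Q'$ to a function $\tilde h$ with $|\nabla\tilde h|\leq C$ which on $P_a'$ equals the value of $h$ at the centre. It has a Lipschitz extension which is constant on each $T_a$ and affine on each $R_{ab}$. Comparing energies, we find that the $\gamma_k$-solutions with boundary value $h$ on $\p Q''$ have a weak limit point $v\in H^1(Z)$ which is constant on each $P'_a$ and has $\mathcal F(v)\leq\mathcal F(\tilde h)$. For $\varphi=v-\tilde h$ this means $\mathcal F(\varphi)\leq-2\mathcal F(\tilde h,\varphi)$. By the trace and Poincar\'e inequalities the step function with values $\varphi_a$ differs from $\varphi$ by at most $C\eta^{1/2}\|\nabla\varphi\|_{L^2(Z)}$ in $L^2(\p Q')$. Hence
\[
\mathcal F(\tilde h,\varphi)=\int_Z\nabla h\cdot\nabla\varphi+\int_{\p Q'}\varphi\cdot M_Jh+O(\eta^{1/2})\|\nabla\varphi\|_{L^2(Z)}.
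\]
The two integrals cancel, and so $\|\nabla(v-h)\|_{L^2(Z)}\leq C\eta^{1/2}$.
\end{proof}

\section{Exact Realization of Networks}
\label{sec:networks}

A \emph{tiling} is a family $\cW$ of closed dyadic cubes with disjoint interiors, such that the sides $\ell_W$ of touching cubes have ratio at most $4$, and $\frac{21}{20}W$ meets only cubes touching $W$. Whitney decompositions, their uniform subdivisions and their subfamilies are examples. Tiles are \emph{adjacent} if their intersection has dimension $n-1$. This defines a graph distance on $\cW$.

An \emph{$L$-network} on $\cW$ is a connected graph of degree at most $L$, with a \emph{home} $W_i\in\cW$ for each node $i$, such that $i\mapsto W_i$ is a quasi-isometry with constants $L$, and with conductances
\[
L^{-1}\ell_i^{n-2}\leq J_{ij}\leq L\ell_i^{n-2},\qquad\ell_i=\ell_{W_i},
\]
on its edges. We also require touching tiles to be at distance at most $L$, and we fix for each tile a \emph{base node} $b(W)$ whose home is within distance $L$ of $W$. The energy of a function on the nodes is $\cE(u)=\sum_{\text{edges}}J_{ij}|u_i-u_j|^2$, and $u$ is \emph{harmonic} at $i$ if $\sum_jJ_{ij}(u_i-u_j)=0$.

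We first convert networks into Cauchy data, and then Cauchy data into finer networks.

\begin{prop}\label{prop:convert}
Let $u$ be an $\R^m$-valued harmonic function on an $L$-network. There are functions $f$ on $\bigcup\p W$ and $g_W$ on $\p W$, obtained by fixed linear formulas from each component of $u$, with the following properties. The constants depend only on $n$ and $L$.
\begin{enumerate}
\item[(a)] The data $(f,g_W)$ are $\kappa$-admissible. They depend only on the values of $u$ within distance $C$ of $b(W)$, and $|f-u_{b(W)}|$ is at most $C$ times the oscillation of these values.
\item[(b)] On a common face $g_W=-g_{W'}$. On the rest of $\p W$ one has $g_W=0$, and $f$ is a convex combination of the $u_{b(W')}$ with $W'$ touching $W$.
\item[(c)] If $\cE(u)<\infty$, then $\sum_W\int_{\p W}f\cdot g_W=\cE(u)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: wires.} Let $B_W$ be a ball in the graph around $b(W)$, with a fixed radius so large that it contains the base nodes of all tiles touching $W$ and all edges at nodes with home $W$. The sets $\{W:i\in B_W\}$ have diameter at most some $r\geq1$. Let $G_W$ be the union of the $B_{W'}$ with $W'$ within distance $r$ of $W$. We say that $W$ \emph{hosts} the nodes and edges of $G_W$. Each $G_W$ is connected, and the hosts of each node form a connected set of tiles. All these sets have bounded size.

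Divide each conductance equally among the hosts of its edge, $J_{ij}=\sum_WJ_{ij}^W$. For each ordered pair $(i,j)$ and each host $W$ of the edge $ij$ choose a shortest path from $W_i$ to $W$ within the hosts of $i$. If $W=W_i$, go to an adjacent tile and back. We call this path a \emph{wire} of $i$, with current $I=J^W_{ij}(u_i-u_j)$. By harmonicity, the currents of the wires of $i$ add up to zero. On the $k$th face crossed by the wire we place two \emph{contacts}, with values
\[
u_i+\frac ak\,\ell_i^{2-n}I,\qquad u_i-kb\,\ell_i^{2-n}I,
\]
through which the currents $(\rho/k)I$ and $(1-\rho/k)I$ pass. The small constants $b,a,\rho>0$ are chosen in this order.

\emph{Step 2: the contacts of one tile.} Rescale so that $\ell_W=1$, and let $(p_e,I_e)$ be the values and entering currents of the contacts on $\p W$. We claim that this finite system is taut and that all $u_i$, $i\in G_W$, are interior, with uniform constants.

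Points $t_1>\dots>t_4$ on a line, with currents of sum zero and positive proper partial sums, form a taut system. Indeed, subtract the currents of a small constant kernel and then join consecutive points by suitable conductances. All points of $(t_4,t_1)$ are interior. This applies to the four contacts of a wire of $i$ passing through $W$. Their partial sums are $\rho/k$, $\rho/k-\rho/(k+1)$, $1-\rho/(k+1)$, and $u_i$ is interior. For small $b$ it also applies to the last contacts of the two wires of an edge $ij$ which end in $W$, and there both $u_i$ and $u_j$ are interior.

Next consider the first contacts of the $N$ wires of a node $i$ with home $W$. Those with values $u_i-bI$ receive the currents $-(1-\rho)I$, and so are taut with the constant kernel $(1-\rho)/(Nb)$. Their mean is $u_i$. If $a/b$ is small, the values $u_i+aI$ are interior for them. If $\rho$ is small, Lemma \ref{lem:perturb} shows that all $2N$ contacts form a taut system with $u_i$ interior. Since $G_W$ is connected, boundedly many applications of Lemma \ref{lem:glue} prove the claim.

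\emph{Step 3: smoothing.} Let $\chi_W$ be a tensor product of one-dimensional cutoffs, equal to $1$ near $W$ and supported in $\frac{21}{20}W$, and put $f_0=\sum\chi_Wu_{b(W)}/\sum\chi_W$. Assign to the contacts disjoint discs of size comparable to $\ell_W$ in the interiors of the respective faces. On the disc of a contact $e$ on a wire of $i$ set
\[
f=(1-\tilde\chi)f_0+\tilde\chi u_i+\chi(p_e-u_i),\qquad g_W=\beta_eI_e,
\]
and set $f=f_0$, $g_W=0$ elsewhere. Here $0\leq\chi\leq\tilde\chi\leq1$ are cutoffs, $\chi=1$ on a smaller disc, and $\tilde\chi=1$ near $\operatorname{supp}\chi$. The smooth probability density $\beta_e$ is supported in $\{\chi\geq1-2\epsilon_0\}$ and positive on $\{\chi\geq1-\epsilon_0\}$.

With respect to $\mu_0=\sum\beta_e\,dS$ the system $(f,I_e)$ is balanced, because $f-p_e$ is parallel to $I_e$ on $\operatorname{supp}\beta_e$. It is taut for small $\epsilon_0$ by Step 2 and Lemma \ref{lem:perturb}. On the set $X_1$ where all $\chi\leq1-\epsilon_0$, the value of $f$ is a convex combination of the $p_e$ with weights bounded below. It is therefore interior for $(f,\mu_0)$, since each $p_e$ is attained on a set of definite measure. Apply Lemma \ref{lem:perturb} to the disjoint union of $\mu_0$ and $1_{X_1}dS$, with zero current on the latter. The sum of these measures is comparable to $dS$, so $(f,g_W)$ is taut and the values on the $(n-2)$-skeleton are interior. The norm bound holds because $|\lambda\cdot I_e|$ and the oscillations of $\lambda\cdot p_e$ and $\lambda\cdot u_i$ are at most $C|\lambda|_f$. This proves (a) and (b).

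Finally, $\int_{\p W}f\cdot g_W$ equals $\sum J^W_{ij}|u_i-u_j|^2$ plus a multiple of $\ell_i^{2-n}|I|^2$ for each contact. The latter terms are summable and cancel between adjacent tiles, which gives (c).
\end{proof}

\begin{prop}\label{prop:exact}
All $\kappa$-admissible data with values in $\R^m$ are realized with a constant $K(n,m,\kappa)$.
\end{prop}

\begin{proof}
Let $Q=[0,1]^n$. After an affine map, possibly lowering $m$, we may assume that $\bar f=0$ and $|\lambda|_f=|\lambda|$. Constant data are trivial. Let $\delta$ be a small dyadic number, depending on $n,m,\kappa$, and let $Q_\ell=[\ell,1-\ell]^n$. For dyadic $\ell\leq\delta$ tile $Q_\ell\setminus Q_{2\ell}$ by cubes of side $\ell$. We shall realize suitable data in the centre cube $Q_{2\delta}$, and leave on the tiles admissible data whose constant does not depend on $\kappa$.

\emph{Step 1: a network.} For each dyadic square $S$ of side $\ell\leq\delta$ in a face $F$, with centre $x_S$, take a \emph{cluster} of nodes $(S,\xi)$, $\xi\in\{\pm e_1,\dots,\pm e_m\}$. Their home is the tile of side $\ell$ nearest to $x_S$. Every tile is a home, and we take its base node there. We call $S$ a \emph{rim} square if it touches $\p F$, and \emph{regular} if $\dist(S,\p F)\geq4\ell$. Put
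\[
u_{S,\xi}=z_S+r_S\xi,\qquad z_S=f(x_S)-\ell g(x_S),\qquad r_S=\begin{cases}\ell^{1/2}&\text{for rim squares},\\ \ell^{9/8}&\text{otherwise}.\end{cases}
\]
To \emph{join} $S$ and $S'$ with weight $w$ and mixing $\tau$ means to add the conductances $\frac w{2m}((1-\tau)\delta_{\xi\xi'}+\frac\tau{2m})$. The current leaving $(S,\xi)$ through this join is
\begin{equation}\label{eq:join}
\frac w{2m}\big(z_S-z_{S'}+(r_S-(1-\tau)r_{S'})\xi\big).
\end{equation}
With $\ell$ the side of $S$, we make the following joins, the first three with a small mixing $\tau_0$.
\begin{enumerate}
\item A square whose parent is not a rim square is joined to it with weight $\ell^{n-2}$.
\item Adjacent non-rim squares of equal side are joined with weight $\ell^{n-2}$ if they are siblings or if $\ell=\delta$, and with weight $\frac32\ell^{n-2}$ otherwise.
\item A rim square is joined to its parent with weight $C_0k(S)\ell^{n-2}$, where $k(S)$ is the number of facets of $F$ that it touches.
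\item Non-regular squares in any faces, with sides $\ell$ and $\ell'\in\{\ell,2\ell\}$ and at distance at most $10n\ell$, are joined with weight $\ell^{n-2}$ and mixing $1$.
\item Each $S$ is joined to itself with mixing $1$ and a weight $w_S$.
\end{enumerate}
For regular or rim squares with $\ell<\delta$ we choose $w_S$ so that the multiples of $\xi$ in \eqref{eq:join} add up to zero, and otherwise we take $w_S=\ell^{n-2}$. The sum of $k(S')$ over the children of $S$ is $2^{n-2}k(S)$. Hence in the two cases $\ell^{2-n}w_S$ equals
\[
(2^{9/8}-1)(1-2^{-1/8})+O(\tau_0),\qquad C_0k(S)(2^{1/2}+2^{-1/2}-2+O(\tau_0))-O(1).
\]
Both numbers are positive for small $\tau_0$ and large $C_0$. Clusters with equal or adjacent homes are joined, and joined clusters have homes at bounded distance. So this is an $L$-network with $L=L(n,m)$.

\emph{Step 2: harmonicity.} For $\ell<\delta$ consider the \emph{load} $e_i=\sum_jJ_{ij}(u_i-u_j)$. It is $O(\ell^{n-1})$ on all clusters. On a regular cluster it vanishes if $f$ is affine and $g$ is constant. Indeed, up to the factor $\ell^{n-2}/2m$, the parent contributes $\ell g+\nabla f\cdot x$, where $x$ is the offset of $x_S$ from the centre of the parent, the children contribute $-\ell g$, and the neighbours contribute $(2-3)\nabla f\cdot x$. Hence the load is $O(\ell^{n-1/2})$ on regular clusters.

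We remove the loads by changing conductances, which preserves the total force and torque. There are two basic operations. A load $e$ at a node $i$ is \emph{pushed} to a joined cluster $S'$ by adding $e\cdot\xi/(2r_{S'})$ to the conductance between $i$ and $(S',\xi)$. This leaves on $S'$ a load of size at most $C|e|\max_\xi|u_i-u_{S',\xi}|/r_{S'}$. A balanced load $e$ on a single cluster $S$ is removed, according to \eqref{eq:H}, by changes of size $C|e|/r_S$ within $S$.

First push the loads of the squares which are neither rim nor regular to rim squares of the same side. This costs changes $O(\ell^{n-3/2})$ and leaves loads $O(\ell^{n-1})$. Let $e_S$ be the resulting load on $S$. The total force of the loads on $S$ and its descendants, and their torque about $z_S$, are $O(\ell^{n-1/2})$ and $O(\ell^{n+1/2})$ for non-rim $S$. For rim $S$ they are $O(\ell^{n-1})$ and $O(\ell^{n-1/2})$. So there is a load $\hat e_S$ on $S$ alone with the same force and torque, of size $O(\ell^{n-5/8})$ and $O(\ell^{n-1})$ respectively. The load
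\[
e_S-\hat e_S+\sum_{S'\text{ child of }S}\hat e_{S'}
\]
is balanced. Push it to $S$ and remove it there. This costs changes $O(\ell^{n-15/8})$ and $O(\ell^{n-3/2})$ respectively. Summing over all $S$ with $\ell<\delta$, only the $\hat e_S$ with $\ell=\delta/2$ remain, and we push these to their parents. Each conductance has changed by $O(\ell^{n-2+1/8})$. So for small $\delta$ we still have a $2L$-network, and $u$ is now harmonic at all nodes with $\ell<\delta$.

The net current which a regular cluster receives from its children is $\ell^{n-1}(g(x_S)+o(1))$, and the currents in the individual edges are $O(\ell^{n-1})$. The non-regular clusters of side $\ell$ carry currents of total size $O(\ell^{1/2})$. Thus the current entering level $\ell$ from the next finer level tends weakly to $g\,dS$, while $u_{S,\xi}-f(x_S)\to0$ uniformly. Since $(f,g)$ is balanced, it follows that the excess currents $I_i=-\sum_jJ_{ij}(u_i-u_j)$ at the \emph{top nodes}, where $\ell=\delta$, form a balanced system $(u_i,I_i)$. Moreover, as $\delta\to0$,
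\begin{equation}\label{eq:top}
I_i=\frac{\delta^{n-1}}{2m}(g(x_S)+o(1))\quad\text{if $S$ is regular},\qquad I_i=O(\delta^{n-3/2})\quad\text{otherwise}.
\end{equation}

\emph{Step 3: the centre cube.} Run the construction of Proposition \ref{prop:convert}, giving each top node one more wire, which carries $I_i$ into $Q_{2\delta}$. The currents at every node again add up to zero, so all tiles receive $\kappa_0(n,m)$-admissible data. The data $(\tilde f,\tilde g)$ on $\p Q_{2\delta}$ are of the form $(F,\pn F)$ with $F$ smooth, since $f_0$ does not depend on the normal variable near a face of $Q_{2\delta}$. We claim that they are taut.

Let $\rho_e$ be the share of $I_i$ passing through the contact $e$. Put $\mu_0=\sum w_e\beta_e\,dS$, where $w_e=\rho_e\delta^{n-1}/2m$ if $S$ is regular and $w_e=\rho_e\delta^{n-2}$ otherwise. On $\operatorname{supp}\beta_e$ we have $\tilde f=f(x_S)+o(1)$. By \eqref{eq:top}, the density of $\tilde g\,dS$ with respect to $\mu_0$ is $g(x_S)+o(1)$ in the first case and $o(1)$ in the second. In the second case $x_S$ is close to the $(n-2)$-skeleton, where $f$ is interior. Hence Lemma \ref{lem:perturb} applies, with $X_0$ the regular contacts and with the kernel of $(f,g)$ averaged over pairs of squares. The system is thus taut with respect to $\mu_0$.

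Let $H$ be the convex hull of the contact values, which has nonempty interior. Tautness at the contact with value $p_e=u_i+\frac ak\delta^{2-n}I_i$ shows that $p_e-tI_i\in\operatorname{int}H$ for some $t>0$. The other contact of this wire lies on the same ray, beyond $u_i$. So $u_i\in\operatorname{int}H$ for all top nodes. The claim now follows as in Step 3 of the preceding proof.

\emph{Step 4: correction.} By Proposition \ref{prop:approx} there are realizable data $(f',g')$ on $\p Q_{2\delta}$ within any given distance $\epsilon$ of $(\tilde f,\tilde g)$. For fixed $\delta$ all possible $(\tilde f,\tilde g)$ are bounded in $C^2$ on each face, and so form a totally bounded set. Finitely many $(f',g')$ therefore suffice, and they are realized with a constant $K(n,m,\kappa,\epsilon)$.

Extend $f'-\tilde f$ to the tiles of side $\delta$ by composing it with the nearest point projection to $Q_{2\delta}$, which is affine on each of them, and by cutting off near $\p Q_\delta$. Add this function to their Dirichlet data, and replace their Neumann data on $\p Q_{2\delta}$ by $-g'$. The forces and torques of these tiles are then $O_\delta(\epsilon)$, and they add up to zero. On a face shared by two of them, the former Dirichlet data take each value of some cluster on a disc of definite size. Adding small multiples of bumps in these discs to the Neumann data, with opposite signs on the two sides, transfers any small force and torque across that face. Along a spanning tree we thus balance all tiles of side $\delta$. The same discs show that $|\lambda|_f\geq c_\delta|\lambda|$ on these tiles. By \eqref{eq:open}, all tiles have $\kappa_1(n,m)$-admissible data once $\epsilon$ is small.

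\emph{Step 5: iteration.} In $Q_{2\delta}$ let $U$ and $j=\gamma\nabla U$ be the realization. In a tile $W$ let $U$ be the harmonic extension of the Dirichlet data, and let $j$ be the gradient of the harmonic function with the given Neumann data. By admissibility,
\begin{equation}\label{eq:energy}
\int_W|\nabla U|^2+|j|^2\leq C(n,m)\int_Wj\cdot\nabla U.
\end{equation}
The tiles of side $\ell$ contribute $O(\ell)$ to these integrals. By Step 2, $U\in H^1(Q)$ has trace $f$, and $j$ is divergence free with normal trace $g$. Here we use that the two wires of an edge and a host form a path of length $O(\ell)$ between the homes of its ends. In particular $\int_Qj\cdot\nabla U=\int_{\p Q}f\cdot g$.

Repeat the construction in every tile, and so on. From the second stage on the constants depend only on $n$ and $m$. At each stage $\gamma$ is defined on at least half of the remaining volume, the boundary data are unchanged, and $(U,j)$ stays bounded in $H^1\times L^2$ by \eqref{eq:energy}. A weak limit satisfies $j=\gamma\nabla U$ almost everywhere.
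\end{proof}

For a network on a Whitney tiling of $\cO$ put $\|u\|_*^2=\sum\ell_i^{n-2}u_i^2$. For $v\in H^1(\cO)$ let $\bar v_i$ be the mean of $v$ over $W_i$. We write $u\sim v$ if $\|u-\bar v\|_*<\infty$, which expresses that $u$ and $v$ have the same boundary values.

\begin{prop}\label{prop:network}
Let $\cO$ be a bounded domain in which Hardy's inequality $\|v/\dist(\cdot,\p\cO)\|_{L^2}\leq C\|\nabla v\|_{L^2}$ holds on $H^1_0(\cO)$. Let $D\Subset\cO'\subset\cO$ be open sets with $\cO'\setminus\overline D$ connected. For each $L$-network on a Whitney tiling of $\cO$ there is a scalar conductivity $\gamma$ whose $H^1$ solutions are all constant in $D$, and for which
\[
\min_{U\in v+H^1_0(\cO)}\int_\cO\gamma|\nabla U|^2=\min_{u\sim v}\cE(u),\qquad v\in H^1(\cO).
\]
Its ellipticity constant depends only on $n,L,D,\cO'$ and the diameter of $\cO$.
\end{prop}

\begin{proof}
Choose an open set $D\Subset D'\Subset\cO'$ and a compact connected set $E\subset\cO'\setminus\overline D$ containing $\p D'$. Subdivide the tiling uniformly until no tile meets both $E$ and $\overline D$. Discard the tiles in $D'$ which do not meet $E$. They cover $\overline D$. Every remaining tile which touches one of them meets $E$, and the tiles meeting $E$ form a connected family. After moving finitely many homes we thus have an $L'$-network on the remaining tiles. We choose one and the same base node for all tiles near the discarded ones.

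On each tile the data of Proposition \ref{prop:convert}, taken for all harmonic $u$, span a space of bounded dimension. Realize a basis of this space by Proposition \ref{prop:exact}, and set $\gamma=1$ in the discarded tiles. By part (b) of Proposition \ref{prop:convert}, each harmonic $u$ yields a solution $U_u\in H^1_{\rm loc}(\cO)$ which is constant in $D$.

The Poincar\'e inequality gives $\cE(\bar v)\leq C\|\nabla v\|_{L^2}^2$. Hardy's inequality, applied to the interpolation $f_0$ on the full tiling, gives $\|u\|_*^2\leq C\cE(u)$ whenever $\|u\|_*<\infty$. So there is a minimizer $u\sim v$, and it is harmonic. By parts (c) and (a), $U_u$ has energy $\cE(u)$ and $(U_u-v)/\dist(\cdot,\p\cO)\in L^2$. Hence $U_u-v\in H^1_0(\cO)$, and $U_u$ is the solution with the boundary values of $v$.
\end{proof}

\section{Coupling Infinitely Many Variables}
\label{sec:couplings}

In this section $c$ and $C$ depend only on $n$, and $k_i=i^{1/(n-1)}$. All objects are abstract for now. They are placed in space in Section \ref{sec:embed}.

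\subsection{Links}
For an oriented edge $e=ij$ write $\nabla_eu=u_i-u_j$. A \emph{link} is a term $b\,\nabla_eu\,\nabla_{e'}u$ added to the energy, where $b$ may have either sign. Small links can be produced by positive conductances. To state this, \emph{mark} some edges with numbers $0<m_e\leq J_e/2$, and put $m_e=0$ on the others. For a finite set $S$ of nodes let $G_S$ be the inverse matrix of the form
\begin{equation}\label{eq:massive}
\sum_{e=ij}(J_e-m_e)(\nabla_ey)^2+2m_e(y_i^2+y_j^2)
\end{equation}
on functions supported in $S$.

\begin{lem}\label{lem:links}
Consider a family of links between marked edges, at most one for each pair, with $e$ occurring in at most $P_e$ of them. Assume that $|b|\leq m_e/8$ if $e=e'$. If $e=ij$ and $e'=i'j'$ differ, assume that
\[
|b|\leq\frac{m_em_{e'}G_S(i,i')}{32P_eP_{e'}}
\]
for a finite connected set $S$ containing both edges, and that each node lies in finitely many of these sets. Then each node can be split into finitely many nodes so that the energy of the new network, minimized over all functions with averages $u_i$, equals $\cE(u)$ plus the links. An $L$-network becomes an $L'$-network, where $L'$ depends only on $L$, $\sup|S|$ and the infimum of $m_e/J_e$ over the marked edges.
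\end{lem}

\begin{proof}
Attach a sign $\sigma_p$ to each link $p$ with $e\neq e'$. Split $i$ according to the signs with $i\in S_p$. A function on the new nodes is then $w_i(\sigma)=u_i+y_i(\sigma)$ with $\mathbb Ey_i=0$. Let $\sigma,\tau$ be independent uniformly distributed sign patterns. Replace the energy of the edge $e=ij$ by the expectation of
\begin{align*}
&(J_e-m_e)(w_i(\sigma)-w_j(\sigma))^2+m_e(1+\delta_e+t_e(\sigma))(w_i(\sigma)-w_j(\tau))^2\\
&\quad+\tfrac12m_e(1-\delta_e-t_e(\sigma)-t_e(\tau))(w_i(\sigma)-w_i(\tau))^2+\tfrac12m_e(1-\delta_e)(w_j(\sigma)-w_j(\tau))^2.
\end{align*}
Here $|\delta_e|\leq1/4$, and $t_e=\sum t_{e,p}\sigma_p$ is a sum over the links at $e$ with $|t_{e,p}|\leq1/(8P_e)$. The factors containing $\delta_e$ are at least $1/2$. The sign $\sigma_p$ can be changed by walking within $S_p$ to a marked edge and back. This proves the claim about $L'$. The expectation equals
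\[
(J_e+m_e\delta_e)(\nabla_eu)^2+(J_e-m_e)\mathbb E(\nabla_ey)^2+2m_e\mathbb E(y_i^2+y_j^2)+2m_e\nabla_eu\,\mathbb E(t_ey_i).
\]
The Walsh coefficients of $y$ decouple, and only those of the $\sigma_p$ have sources. The minimum over the coefficient of $\sigma_p$ is $-\langle s,G_{S_p}s\rangle$, where $s=m_et_{e,p}\nabla_eu\,1_i+m_{e'}t_{e',p}\nabla_{e'}u\,1_{i'}$. By assumption we can choose $t_{e,p},t_{e',p}$ so that the cross term is the link. Since $G_{S_p}(i,i)\leq1/(2m_e)$, the diagonal terms at $e$ add up to at most $\frac1{128}m_e(\nabla_eu)^2$. We use $\delta_e$ to cancel them and to produce the link with $e=e'$.
\end{proof}

By the Neumann series, $G_S(i,i')$ is at least the product of the $J_e-m_e$ along a simple path in $S$ from $i$ to $i'$, divided by the product of the diagonal entries of \eqref{eq:massive} at the nodes of that path. We refer to this as the \emph{path bound}.

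\subsection{Cables}
The model \emph{cable} is the cube $[-2,3]^n$ with the following structure. Its \emph{core} $X=[0,1]^n$ carries the conductivity $A_X$ obtained from the Euclidean unit ball by the radial bi-Lipschitz map onto $X$. For $j\geq0$ the set $\{2^{-j}\leq\dist_\infty(x,X)\leq2^{1-j}\}$ is tiled by cubes of side $2^{-j}$. These are the nodes of a network in which adjacent tiles of sides $\ell\leq\ell'$ are connected with conductance $\ell^{n-2}$.

The \emph{ends} are the faces $F^+=X\cap\{x_n=1\}$ and $F^-=X\cap\{x_n=0\}$. Over each dyadic square $S\subset F^\pm$ lies a tile $T_S$ of the same side $\ell$. The two nodes $T_{F^\pm}$ are the \emph{poles}. The edges from $T_S$ to the tiles over the children of $S$ are the \emph{ports} of $S$. We also attach to $T_S$ a new node by a single edge of conductance $\ell^{n-2}$, the \emph{register} of $S$. Ports and registers are called \emph{terminals}, and are identified with the variables $\ell^{(n-2)/2}\nabla_eu$. A register $y$ is thus a free variable with energy $y^2$. We always list terminals by decreasing $\ell$.

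A \emph{state} is a pair of $v\in H^1(X)$ and a function $u$ on the nodes such that $u\sim v$, for an $H^1$ extension of $v$. Its energy is $\int_XA_X\nabla v\cdot\nabla v+\cE(u)$. A cable of \emph{size} $\ell$ is the model dilated by $\ell$, with conductances multiplied by $\ell^{n-2}$.

Let $H$ be the Hilbert space of states vanishing at both poles, with the energy norm, and let $G$ be the dual inner product. Every state is the orthogonal sum of an element of $H$ and the \emph{equilibrium}, which minimizes the energy for the given pole values. The equilibrium has energy $\sigma\ell^{n-2}(u_{T_{F^+}}-u_{T_{F^-}})^2$ with $\sigma=\sigma(n)$. We call this the \emph{resistor term} of the cable.

\begin{lem}\label{lem:cable}
For $i\geq1$ there are linear combinations $\lambda_i^\pm$ of the first $Ci$ ports at $F^\pm$, with coefficients at most $e^{Ck_i}$, which vanish on all equilibria and satisfy $G(\lambda_i^+,\lambda_j^-)=\delta_{ij}$.
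\end{lem}

\begin{proof}
Let $u^\ell$ be the step function on $F^+$ with the value $u_{T_S}$ on each square $S$ of side $\ell$. On $H$ we have $\|u^\ell-u^{\ell/2}\|_{L^2}\leq C\ell^{1/2}\|(v,u)\|_H$. Hence $\|u^\ell-v\|_{L^2(F^+)}\leq C\ell^{1/2}\|(v,u)\|_H$, and $\|v\|_{H^1(X)}\leq C\|(v,u)\|_H$.

For dyadic $k$ let $Y_k$ be the space of functions on $F^+$ which are constant on the squares of side $1/(2k)$ and have mean zero on those of side $1/k$. Its dimension is at least $k^{n-1}$. For $g\in Y_k$ let $s_g=\int g\,u^{\epsilon/k}$, with a small dyadic constant $\epsilon$. If $\|g\|_{L^2}=1$, this is a combination of the first $Ck^{n-1}$ ports with coefficients at most $Ck^C$. Let $\iota$ be the reflection in the plane $x_n=1/2$. We claim that then
\begin{equation}\label{eq:transmit}
G(s_g,\iota s_g)\geq e^{-Ck}.
\end{equation}

Let $w\in H$ represent $s_g+\iota s_g$. Since $\int g\,u^{1/k}=0$, we have $\|w\|_H\leq Ck^{-1/2}$. Testing with a sum of bumps of size $1/k$ centred on $F^+$, with the values of $g$ as heights, gives $\|w\|_H\geq ck^{-1/2}$. These bounds are uniform for small $\epsilon$. As $\|w\|_H^2=2s_g(w)$, we obtain $\int_{F^+}gw\geq c/k$ once $\epsilon$ is small. Transplanted to the unit ball, the core part of $w$ is therefore an even harmonic function with
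\[
\|w\|_{L^2(\p B_1)}^2\geq ck^{-2},\qquad\|w\|^2_{H^{1/2}(\p B_1)}\leq Ck^{-1}.
\]
Half of the first norm comes from spherical harmonics of degree at most $Ck$, and so $\|w\|_{L^2(B_{1/2})}\geq e^{-Ck}$. The normal derivative of $w$ vanishes on the equatorial disc $\Sigma$. The H\"older stability of the Cauchy problem \cite[Theorem 1.7]{ARRV09} and the three balls inequality give $\|w\|_{L^2(B_{1/2})}\leq C\|w\|_{H^{1/2}(\Sigma)}^\alpha\|w\|_{H^1(B_1)}^{1-\alpha}$ with $\alpha=\alpha(n)>0$. Thus $\|w\|_{H^{1/2}(\Sigma)}\geq e^{-Ck}$.

Insert midpoints in the edges crossing the plane of symmetry, which does not affect $G(s_g,\iota s_g)$. Then $H=H_+\oplus H_0\oplus H_-$, where $H_\pm$ consists of the states vanishing on the plane and on the opposite side. Elements of $H_0$ are determined by their values on the plane, and hence are even. The representative of $s_g$ is orthogonal to $H_-$, and that of $\iota s_g$ to $H_+$. Both have the projection $\frac12P_0w$ to $H_0$. Therefore $G(s_g,\iota s_g)=\frac14\|P_0w\|_H^2\geq c\|w\|^2_{H^{1/2}(\Sigma)}$, which proves \eqref{eq:transmit}.

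Now define $\lambda_i^+$ and $\lambda_i^-=\iota\lambda_i^+$ inductively. Take the least dyadic $k$ with $k^{n-1}>i$, and a unit vector $g\in Y_k$ such that $s_g$ vanishes on equilibria and $G(s_g,\lambda_j^-)=0$ for $j<i$. These are $i$ linear conditions. Put $\lambda_i^+=G(s_g,\iota s_g)^{-1/2}s_g$.
\end{proof}

\subsection{Junctions}
Fix an integer $r_0=r_0(n)\geq2$, specified in Section \ref{sec:assembly}, and then a small dyadic $\theta=\theta(n)$. A \emph{junction} of size $\ell$ consists of a \emph{large square} $S$ of side $\ell$, which is a dyadic square in an end of some cable, and of at most $r_0$ ends of other cables with dyadic sizes in $[\theta^2\ell,\theta\ell]$. The poles at these ends are identified with the node $T_S$, the \emph{ground}. The terminals of the junction are those of all dyadic subsquares of $S$ and of the small ends. A \emph{task} of \emph{margin} $\mu$ and \emph{length} $N$ is a quadratic form
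\[
\sum_{a,b\leq N}B_{ab}z_az_b,\qquad|B_{ab}|\leq e^{-\mu(k_a+k_b)},
\]
in these terminals, which is added to the energy. Our aim is to replace tasks by cables and links.

A cable together with two tasks couples distant registers. Let $y,y'$ be the first $N$ registers of an end in each of the two junctions joined by the cable, and let $|B_{ij}|\leq e^{-\mu(k_i+k_j)}$ with $\mu\geq C$. Put
\[
s=\sum_{i\leq N}e^{-\mu k_i/2}y_i\lambda_i^+,\qquad s'=-\sum_{i\leq N}e^{\mu k_i/2}(By')_i\lambda_i^-.
\]
For a state $w$ of the cable, $2s(w)+G(s,s)$ and $2s'(w)+G(s',s')$ are tasks of margin $c\mu$ and length $CN$ at the two junctions. Add them to the energy and minimize over $w$, keeping registers and poles fixed. By Lemma \ref{lem:cable}, what remains besides the register energies and the resistor term is
\begin{equation}\label{eq:couple}
-G(s+s',s+s')+G(s,s)+G(s',s')=2\langle y,By'\rangle.
\end{equation}

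Next let $\cJ_1,\dots,\cJ_P$, $P\geq2$, be junctions which can each accept one more end of size $\ell_0$, and let $2^{d-1}\geq P$. A \emph{circuit of depth $d$} is obtained by attaching to each $\cJ_p$ a rooted tree, whose edges are cables and whose vertices are junctions. The root $\cJ_p$ has one child, the other vertices have at most two, and there are $P$ leaves $(p,1),\dots,(p,P)$, all at depth $d$. The cables arriving at depth $m$ have size $\theta^{m-1}\ell_0$ and provide the large squares. For $p\neq q$ the leaves $(p,q)$ and $(q,p)$ are connected by a \emph{cross cable} of size $\theta^d\ell_0$.

\begin{lem}\label{lem:circuit}
For each $p$ let $z_p=(z_{p,i})_{i\leq N}$ consist of at most $C$ outside variables, followed by the first terminals, or the first registers, below the large square of $\cJ_p$. Let $\cB=\sum_{p,q}\langle z_p,B_{pq}z_q\rangle$ with $|(B_{pq})_{ij}|\leq e^{-\nu(k_i+k_j)}$ and $\nu\geq Cd^2$. Then there are tasks of margin $c\nu/d$ and length $CN$ at the junctions of the circuit, and at most $C$ links for each $p$, with the following property. Their sum with the energies of the new cables, minimized over all new variables except the grounds, equals $\cB$ plus the resistor terms. The links have coefficients at most $e^{-c\nu/d}$, and involve only the outside variables in $z_p$ and the first $C$ registers of the new end at $\cJ_p$.
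\end{lem}

\begin{proof}
Let $\mu=\nu/(d+3)$ and $E=\operatorname{diag}(e^{-\mu k_i})_{i\leq N}$. At each vertex $x$ of a tree let $y_x$ be the first $N$ registers below the large square, or of the new end if $x$ is a root. Put $\eta_x=y_x-Ey_{x'}$, where $x'$ is the parent of $x$ and $y_{x'}=z_p$ at the root. Let $y$ be the vector of all leaf variables, and consider
\begin{equation}\label{eq:tree}
\sum_x|\eta_x|^2+\langle y,B'y\rangle,
\end{equation}
where the symmetric matrix $B'$ has only blocks $B'_{pq}$ between the leaves $(p,q)$ and $(q,p)$. The $\eta_x$ are independent variables, and $y=\hat z+T\eta$ with $\hat z_{(p,q)}=E^{d+1}z_p$ and $\|T\|^2\leq4P$. For small $B'$ the minimum of \eqref{eq:tree} is $\langle\hat z,B'(I+TT^*B')^{-1}\hat z\rangle$. It equals $\cB$ if
\[
B'_{pq}=E^{-d-1}B_{pq}E^{-d-1}+\sum_{p',q'}\big[B'TT^*(I+B'TT^*)^{-1}B'\big]_{(p,q'),(q,p')}.
\]
Measure $B'$ by the Hilbert--Schmidt norm of $E^{-1}B'E^{-1}$. The first term on the right has norm at most $CPe^{-\mu}$. The second has the factor $B'$ at both ends, so it is quadratically small in the same norm, with a constant $CP^C$. As $\mu\geq C\log P$, the contraction principle yields a solution of norm at most $1$.

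Now expand \eqref{eq:tree}. The terms $|y_x|^2$ are the register energies. Each cable corresponds to one cross term between its two junctions, which we produce by \eqref{eq:couple}. The terms containing outside variables are the links, and all other terms are tasks.
\end{proof}

The next lemma contains the gain on which the construction rests. Dividing the terminals into $P$ groups multiplies the margin by $P^{1/(n-1)}$, whereas bringing all pairs of groups together costs only a power of $\log P$. We mark all terminals with $m_e=J_e/2$.

\begin{lem}\label{lem:split}
Let $s\geq C$. Consider a junction of size $\ell$ whose ground has total conductance at most $\Gamma\ell^{n-2}$, $\Gamma\geq2$, and let $d=\lceil C(s^2+\log\Gamma)\rceil$. A task of margin $\mu\geq Cd^2$ and length $N$ can be replaced, without changing the minimized energy, by
\begin{itemize}
\item a circuit of depth $d$, whose junctions have $\Gamma\leq\Gamma_0(n)$ and carry tasks of margin $c2^s\mu/d$ and length $C(1+2^{-s}N)$, and
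\item at most $2^{Cs}$ links which satisfy the hypotheses of Lemma \ref{lem:links} with $|S|\leq Cs$.
\end{itemize}
If $N\leq2^s$, the links alone suffice.
\end{lem}

\begin{proof}
Let $S_1,\dots,S_P$ be the squares of side $2^{-s}\ell$ in the junction, so that $P$ is comparable to $2^{s(n-1)}$. Make each $S_p$ the large square of a new junction $\cJ_p$. The terminals of larger squares are called \emph{upper}. Their number lies between $P$ and $CP$. The part of the task which involves only upper terminals is a family of links. If $N\leq2^s$ we stop here.

Otherwise distribute the upper terminals evenly among the $\cJ_p$ as outside variables. If the $i$th member of a group is not upper, its index in the original junction is at least $cPi$. If it is upper, then $i\leq C$. So the rest of the task satisfies the assumption of Lemma \ref{lem:circuit} with $\nu=c2^s\mu$ and with length $C(1+N/P)$. Apply that lemma with $\ell_0=\theta2^{-s}\ell$, and minimize the resistor terms over the grounds of the trees other than the roots. This leaves a nonnegative form in the values at the nodes $T_{S_p}$. Taking the grounds constant on each tree, we see that it is bounded by the sum of the cross terms $\sigma(\theta^d\ell_0)^{n-2}(u_{T_{S_p}}-u_{T_{S_q}})^2$. Hence it is a form in the upper ports with coefficients at most $2^{Cs}\theta^d$. We cancel it by further links.

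All links connect edges within distance $Cs$ of the ground. By the path bound, Lemma \ref{lem:links} allows coefficients up to $e^{-Cs^2}/\Gamma$ in the normalized variables. This remains so when the lemma is applied repeatedly, because an edge takes part in the links of at most two applications. Our coefficients are at most $e^{-\mu}$, $e^{-c\nu/d}$ and $2^{Cs}\theta^d$, and thus are small enough.
\end{proof}

We now fix $s$ so large that $c2^s/d\geq1$ for $\Gamma=\Gamma_0$, and that $C(1+2^{-s}N)\leq N/2$ for $N>2^s$. Let $\mu_0=Cd^2$ with this $d$. Then Lemma \ref{lem:split} can be applied again to all the tasks that it creates. After finitely many generations, \emph{a task of margin $\mu_0$ and any length at a junction with $\Gamma\leq\Gamma_0$ has been replaced entirely by cables and links}. The length affects only the number of generations.

\section{Perfect Cloaking}
\label{sec:cloak}

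Choose a smooth domain $D_1\Subset\Omega\Subset D_2$ so large that $\Omega\setminus\overline D_1$ is connected. It suffices to prove (i) and (ii) of Theorem \ref{thm:cloak} in $\Omega$, and to keep $A_0$ outside. From now on $\Lambda$ refers to $\Omega$, and constants may depend on $n,\Omega,A_0$.

\subsection{A network with exponentially small couplings}
\label{sec:model}
Take a Whitney tiling of $\Omega$ by cubes $Q$ with $5Q\subset\Omega$, and divide each $Q$ into $R^n$ \emph{cells} $W$, where $R$ is a large dyadic number. We call objects \emph{near} each other if they are at most $C(n)$ Whitney cubes apart. For an edge $e$ between adjacent cells put $z_e=\ell_W^{(n-2)/2}\nabla_eu$.

\begin{prop}\label{prop:model}
For all large $R$ there is an $L(R)$-network whose nodes are the cells, with $J_{WW'}\leq C\ell_W^{n-2}$, with edges only between near cells, and with $J_{WW'}\geq c\ell_W^{n-2}$ for adjacent cells. Its energy $\cE_0$ has the following properties.
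\begin{enumerate}
\item[(a)] There are quadratic forms $\cB_Q^N$ in the variables $z_e$ and in auxiliary variables $y_{Q',i}$, $i\leq N$, with $e$ and $Q'$ near $Q$, such that for all $f\in H^1(\Omega)$
\[
\lim_{N\to\infty}\ \inf_{u\sim f,\ y\in\ell^2}\Big(\cE_0(u)+|y|^2+\sum_Q\cB_Q^N\Big)=\langle\Lambda_{A_0}f,f\rangle.
\]
The coefficient of the product of two variables is at most $e^{-c(R+k+k')}$, where $k=k_i$ for $y_{Q',i}$ and $k=0$ for $z_e$.
\item[(b)] Let a form on the same graph differ from $\cE_0$ by at most $CR^{-3n}\|u\|_*^2$. Restrict it to functions supported in a ball of a sufficiently large radius $r(R)$ around $W$. Then the entry of its inverse at $W,W'$ is at least $c(R\ell_W)^{2-n}$ for all $W'$ near $W$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: an exact model.} Let $\ell$ and $\bar v$ be the step functions given by the sides of the cells and by the means of $v$. For a small constant $\lambda>0$ put
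\[
\cE^+(u,v)=\int_\Omega A_0\nabla v\cdot\nabla v+\lambda\sum_W\ell_W^{n-2}(\bar v_W-u_W)^2,\qquad\mathcal Lv=-\di A_0\nabla v+\lambda\ell^{-2}\bar v.
\]
By the Poincar\'e inequality, $\cE^+(0,v)$ is comparable to $\|v\|_\ell^2=\int|\nabla v|^2+\ell^{-2}v^2$, uniformly in $R$. Coercivity survives conjugation by $e^\psi$ if $|\nabla\psi|\leq c/\ell$. Hence, with the dual norm on the right,
\begin{equation}\label{eq:CT}
\|e^\psi v\|_\ell\leq C\|e^\psi\mathcal Lv\|_{\ell}'
\end{equation}
whenever the left side is finite. Let $\phi_W\in H^1_0(\Omega)$ solve $\mathcal L\phi_W=\lambda\ell^{-2}1_W$. Then $\sum u_W\phi_W$ minimizes $\cE^+(u,\cdot)$ for finitely supported $u$. By \eqref{eq:CT} and local boundedness, $\phi_W$ is $O(e^{-cd(W,W')})$ on $W'$, both uniformly and in the scaled $H^1$ norm. Here $d$ is the distance between cells. The number and the sizes of the cells at distance $d$ vary at most like $(1+d)^Ce^{Cd/R}$. So $\sum\phi_W$ converges, and it equals $1$ by \eqref{eq:CT} with a decaying weight.

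We claim that every bounded $w\geq0$ with $\mathcal Lw\geq0$ satisfies
\begin{equation}\label{eq:harnack}
\bar w_W\leq C^{1+d(W,W')}\inf_{W'}w.
\end{equation}
If $W_1,W_2$ are equal or adjacent, the weak Harnack inequality \cite[Theorem 8.18]{GT01} gives
\[
\bar w_{W_1}\leq C_1\inf_{W_2}w+C_1\lambda\max_{d(W_2,W_3)\leq C_1}\bar w_{W_3},
\]
with $C_1$ independent of $\lambda$. Thus $M=\sup_W(2C_1)^{-d(W,W')}\bar w_W$ satisfies $M\leq C_1\inf_{W'}w+M/2+C\lambda M$, and \eqref{eq:harnack} follows for small $\lambda$. If $\phi_W$ had a negative minimum, \eqref{eq:harnack} would force $\phi_W-\min\phi_W$ to vanish identically, contrary to the decay. So $\phi_W\geq0$. The form $\mathcal M(u)=\min_{v\in H^1_0}\cE^+(u,v)$ has the off-diagonal entries $-J^0_{WW'}$, where
\[
J^0_{WW'}=\lambda\ell_{W'}^{n-2}\,(\overline{\phi_W})_{W'}\geq0.
\]
Testing with a bump in $W$ gives $\lambda\ell_W^{n-2}(\overline{\phi_W})_W=\cE^+(0,\phi_W)\geq c\ell_W^{n-2}$. By \eqref{eq:harnack}, $J^0_{WW'}\geq c\ell_W^{n-2}$ for adjacent cells.

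\emph{Step 2: localization.} Cut $\phi_W$ off at distance $R\ell_W/100$ from $W$, and divide by the sum of all the functions so obtained. This gives a partition of unity $\phi_W'$ with $\|\phi'_W-\phi_W\|_\ell^2\leq e^{-cR}\ell_W^{n-2}$. Let $\Phi u=\sum u_W\phi_W'$. The form $\cE^+(u,\Phi u)$ is a sum of local forms which annihilate constants. So it equals $\sum J'_{WW'}(u_W-u_{W'})^2$, summed over near cells, with $J'=J^0+O(e^{-cR})\ell_W^{n-2}$. Raise all these coefficients to at least $e^{-cR}\ell_W^{n-2}$. This defines $\cE_0$. The difference $\cE^+(u,\Phi u)-\cE_0(u)$ is a local form in the $z_e$ with coefficients $O(e^{-cR})$.

For (b), note that $\mathcal M\geq cR^{-2}\|u\|_*^2$ by Hardy's inequality. The inverse of $\mathcal M$ is the Dirichlet Green function of $A_0$ averaged over $W\times W'$, plus a positive diagonal. For near cells it is at least $c(R\ell_W)^{2-n}$, by \cite{GW82} and Harnack's inequality. The form in (b) differs from $\mathcal M$ by $CR^{-3n}\|u\|_*^2$, which changes these entries by $O(R^{4-3n})\ell_W^{2-n}$. Since it has finite range and is bounded and coercive, its inverse is given by a Neumann series. The first terms of this series are unaffected by restriction to a large ball, and (b) follows.

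\emph{Step 3: the remainder.} Let $\chi_Q$ be a partition of unity with supports in $\frac{11}{10}Q$. For solutions $h$ of $\di A_0\nabla h=0$ in $3Q$, taken modulo constants and with the energy norm, define
\[
K_Qh=\chi_Q(h-\Phi\bar h),
\]
measured in $\|\cdot\|_\ell$. We claim that the singular values of $K_Q$ satisfy
\begin{equation}\label{eq:sv}
s_i\leq e^{-c(R+k_i)}.
\end{equation}
Subtract the mean from $h$ and cut off outside $2Q$ to obtain $v\in H^1_0(3Q)$. Then $\mathcal L(v-\sum\bar v_W\phi_W)=-\di A_0\nabla v$ vanishes in $2Q$, and \eqref{eq:CT} gives $\|K_Q\|\leq e^{-cR}$.

On the other hand, $K_Q$ factors through the restriction to $2Q$, followed by a map of norm at most $R^C$. Write this restriction as a product of $k$ restrictions between equally spaced concentric cubes. Each factor is a contraction. By the Caccioppoli and Poincar\'e inequalities it has norm at most $1/2$ on the solutions which have equal means on all cubes of side $c\ell_Q/k$ in the intervening shell. This subspace has codimension at most $Ck^{n-1}$. Taking $i$th exterior powers with $i=2Ck^{n-1}$, we see that the product of the first $i$ singular values of the restriction is at most $2^{-ki/2}$. So $s_i\leq R^Ce^{-ck_i}$. The geometric mean of the two bounds is \eqref{eq:sv}.

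Extend $K_Q$ to $H^1(3Q)$ by the orthogonal projection onto solutions. Its singular value decomposition reads $K_Qv=\sum_iU_{Q,i}(v)V_{Q,i}$, where both factors have norm at most $s_i^{1/2}$ and $U_{Q,i}(1)=0$. Put
\[
v=\Phi u+\sum_{Q,\,i\leq N}y_{Q,i}V_{Q,i},\qquad\mathcal F_N(u,y)=\cE^+(u,v)+\sum_{Q,\,i\leq N}|y_{Q,i}-U_{Q,i}(v)|^2.
\]
Expanding, $\mathcal F_N=\cE_0(u)+|y|^2+\sum\cB_Q^N$, with the locality and the bounds stated in (a). If $u\sim f$, then $v-f\in H^1_0(\Omega)$, and so $\mathcal F_N\geq\langle\Lambda_{A_0}f,f\rangle$. Conversely, let $h$ be the solution with boundary value $f$, and take $u=\bar h$ and $y_{Q,i}=U_{Q,i}(h)$. Since $h=\Phi\bar h+\sum K_Qh$, we have $\|v-h\|_\ell\to0$ as $N\to\infty$. Hence $\mathcal F_N\to\cE^+(\bar h,h)=\langle\Lambda_{A_0}f,f\rangle$.
\end{proof}

\subsection{Replacing the couplings by cables}
\label{sec:assembly}
For each cell $W$ take a cable of size $R^{-5n}\ell_W$, identify both its poles with the node $W$, and make one end the large square of a junction $\cJ_W$. Distribute the variables $y_{Q,1},y_{Q,2},\dots$ cyclically among the $R^n$ cells of $Q$, and represent them by the first registers below these large squares. Assign each $z_e$ to one of its two cells as an outside variable. The $j$th variable of a cell then has $R+k\geq cRk_j$.

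Thus each $\cB_Q^N$ satisfies the assumptions of Lemma \ref{lem:circuit} with $\nu=cR$ and $P\leq CR^n$. Each cell takes part in at most $r_0(n)$ of these forms, and this is our choice of $r_0$. Near cells have comparable sides, so for small $\theta$ a common size $\ell_0$ is available. We replace each $\cB_Q^N$ by a circuit of depth $d=\lceil C_2\log R\rceil$, and we identify all grounds of the tree attached to $\cJ_W$ with the node $W$. Only the resistor terms of the cross cables survive. They add up to a form in near pairs $z_e,z_{e'}$ with coefficients at most $R^C\theta^d$, and we cancel it by links.

Mark the edges between adjacent cells with $m_e=R^{-3n}J_e$. The cable edges at $W$ have total conductance at most $R^{-3n}\ell_W^{n-2}$. So Proposition \ref{prop:model}(b) applies to \eqref{eq:massive} on functions supported on cells. It follows that Lemma \ref{lem:links} allows links between near $z_e,z_{e'}$ with coefficients up to $R^{-C}$, where $C$ does not depend on $C_2$. We fix $C_2$ so that our links are of this size. The links from Lemma \ref{lem:circuit} have coefficients $e^{-cR/\log R}$, and for large $R$ they are allowed by the path bound.

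The junctions constructed so far have $\Gamma\leq R^C$ and carry tasks of margin $cR/\log R$. For large $R$, Lemma \ref{lem:split} applies to each of them, and yields tasks of margin $cR/\log^2R\geq\mu_0$ at junctions with $\Gamma\leq\Gamma_0$. We now fix $R$. We eliminate all these tasks by the recursion at the end of Section \ref{sec:couplings}, and finally all links by Lemma \ref{lem:links}.

The result consists only of cores and of a graph with positive conductances. Minimizing over the new variables in the reverse order of their creation, we recover exactly
\begin{equation}\label{eq:final}
\cE_0(u)+|y|^2+\sum_Q\cB_Q^N.
\end{equation}

\subsection{Placing the cables}
\label{sec:embed}
In this subsection constants may depend on $R$ and $D_1$, but not on $N$. We place each cable by a bi-Lipschitz map into $\Omega$, which is an isometry on the two slabs of its cube that lie beyond the ends. At a junction with large square $S$, the slabs of the small cables stand on the face of $T_S$ which is farthest from $S$. We use $r_0$ disjoint positions in the interior of this face, fixed in advance, which exist if $\theta$ is small.

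First place the junctions of Section \ref{sec:assembly} whose ground is a cell $W$ inside that cell. There is room, since they number at most $R^{2n}$ and have size at most $R^{-5n}\ell_W$. Let the cables between them follow thin polyhedral tubes in general position. As $n\geq3$, the tubes can be chosen disjoint and disconnect no Whitney cube. The circuit of $Q$ stays near $Q$ and has bounded complexity. Split the Whitney cubes into finitely many classes whose members are far apart, and treat the classes in turn. At each step only finitely many local patterns occur up to similarity, so the bi-Lipschitz constants are uniform. Finitely many of the cables meet $\overline D_1$. We place them in the connected set $\Omega\setminus\overline D_1$ instead, again without disconnecting it. Let $\cO'$ be the complement in $\Omega$ of all cables placed so far. It does not depend on $N$, and $\cO'\setminus\overline D_1$ is connected.

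Next, whenever Lemma \ref{lem:split} attaches a circuit to a junction of size $\ell$, call the union of the tiles over its squares of side larger than $2^{-s}\ell$ its \emph{workspace}. It has connected interior, and its boundary contains the faces of the tiles $T_{S_p}$ on which the circuit stands. We place the circuit in the workspace, using thin tubes, so that it meets the boundary only where it stands. The junctions fit, because their sizes decrease by the factor $\theta$ along each tree. We arrange that the \emph{remainder}, the workspace with these cables removed, is a connected Lipschitz polyhedron. There are finitely many types of junctions and circuits. We fix one placement for each type and use similar copies of it. Distortions therefore do not accumulate from one generation to the next. Each tile belongs to at most one workspace.

Let $\cO_N$ be $\Omega$ with all cores removed.

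\begin{lem}\label{lem:geometry}
The graph of Section \ref{sec:assembly} is an $L$-network on a Whitney tiling of $\cO_N$, with $L$ independent of $N$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:links} it is enough to consider the graph before its nodes are split. The set $\cO_N$ is partitioned into \emph{pieces} of three kinds: the sets $Q\cap\cO'$, the remainders, and those tiles of cables which belong to no workspace. The boundary of a workspace is covered by its remainder, except for the squares on which its circuit stands. These squares touch only pieces of the next generation, and they cover no whole face of a tile. So touching pieces have comparable sizes, and a piece together with those touching it forms one of finitely many configurations, up to scaling and bounded distortion. In particular the union of the touching pieces contains a neighbourhood of the given one of comparable width. Also, each piece lies within a bounded multiple of its size from a core or from $\p\Omega$. Hence its size is comparable to its distance from $\p\cO_N$, and the graph of touching pieces is quasi-isometric to the Whitney tiling of $\cO_N$.

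Send each cell to the piece of its Whitney cube. Send each tile, with its register, to itself or to the remainder of its workspace. For identified nodes make any one of the choices, which are a bounded number of pieces apart. This map has bounded multiplicity and coarsely dense image. Degrees are bounded, and conductances are comparable to the size of the piece to the power $n-2$. The ends of an edge go to pieces at bounded distance.

Conversely, if two pieces touch, they come from touching Whitney cubes, from touching tiles of one cable, or from the outermost layer of a cable and the place where that cable lies or stands. In the first two cases their nodes are clearly at bounded distance. In the last case one passes through a pole, along a tree of bounded depth to its root, and from there through at most $Cs$ ports, or through boundedly many cells. So the map is a quasi-isometry.
\end{proof}

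\begin{proof}[Proof of Theorem \ref{thm:cloak}]
For fixed $N$, every core has size at least $c_N$ times its distance from $\p\Omega$. So the complement of $\cO_N$ has density bounded below in all balls centred on $\p\cO_N$, and Hardy's inequality holds in $\cO_N$ \cite{Le88}. Its constant may depend on $N$, but it does not enter the ellipticity constant in Proposition \ref{prop:network}. Let $A_N$ be the conductivity from that proposition in $\cO_N$, with $D=D_1$, and let $A_N$ be the push-forward of $A_X$ in each core. By Lemma \ref{lem:geometry} and the uniform bi-Lipschitz bounds, all $A_N$ satisfy \eqref{eq:ell} with the same $K$. All their solutions are constant in $D_1$, and
\[
\langle\Lambda_{A_N}f,f\rangle=\min_{v\in f+H^1_0(\Omega)}\Big(\int_{\Omega\setminus\cO_N}A_N\nabla v\cdot\nabla v+\min_{u\sim v}\cE(u)\Big).
\]
A pair $(v,u)$ on the right determines a state of each cable and values on the cells with $u\sim f$. Conversely, every such collection of finite energy arises in this way, as one sees by interpolating $u$ in $\cO_N$ with a Whitney partition of unity. So the right side is the infimum of \eqref{eq:final}. By Proposition \ref{prop:model} it tends to $\langle\Lambda_{A_0}f,f\rangle$.

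The class \eqref{eq:ell} is sequentially compact for $H$-convergence \cite{MT97}. That is, along a subsequence there is a conductivity $A$ such that for every boundary value the solutions and their currents converge weakly, in $H^1$ and $L^2$ respectively, to those of $A$. The energies converge as well. Hence $\Lambda_A=\Lambda_{A_0}$, and all solutions for $A$ are constant in $D_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:calderon}]
Since $\p D_2$ is connected, it has a connected collar whose closure is disjoint from $E$. Apply Theorem \ref{thm:cloak} with $D_1$ the complement of that closure, and replace $A$ by $A_1$ on $E$. All solutions have vanishing gradient there, so neither they nor their energies change.
\end{proof}

\section{Optimality}
\label{sec:optimal}

The anisotropy in our construction comes from the cores, which are stretched so that they transmit many modes around the hidden region. We now show that an isotropic medium cannot make up for the modes which are lost in that region.

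\begin{proof}[Proof of Theorem \ref{thm:iso}]
Suppose that doubling $\gamma$ in a ball leaves the Dirichlet-to-Neumann map unchanged. Then the minimizers for the larger conductivity are also minimizers for $\gamma$, and their gradients vanish in the ball. After scaling, $D_2\Subset(0,1)^n$, and all solutions are constant in a dyadic cube $D'\times I$, where $D'\subset(0,1)^{n-1}$. Extend $\gamma$ by $1$ to $\mathbb T^{n-1}\times\R$, with $\mathbb T=\R/\mathbb Z$. Let $e_j$ be real orthonormal eigenfunctions of $-\Delta$ on $\mathbb T^{n-1}$ for the positive eigenvalues $\omega_1^2\leq\omega_2^2\leq\cdots$. Since $\Lambda_\gamma=\Lambda_1$, there are solutions $v_j$ which equal $e^{-\omega_jx_n}e_j$ outside $D_2$. For $t\in[0,1]$ the matrix
\[
E(t)=\Big(\int_{x_n>t}\gamma\nabla v_j\cdot\nabla v_l\Big)_{j,l\leq N}
\]
is positive definite and absolutely continuous, and
\begin{equation}\label{eq:det}
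\log\det E(0)-\log\det E(1)=2\sum_{j\leq N}\omega_j.
\end{equation}

For almost every $t$, integration by parts gives $E_{jl}(t)=-\int_{x_n=t}\gamma v_j\p_nv_l$. Fix such a $t$, and let $\|\cdot\|$ be the norm of $L^2(\gamma\,dx')$ on the slice. Choose a basis of the span of $v_1,\dots,v_N$, again denoted by $v_j$, for which $E(t)=I$ and the restrictions to the slice are orthogonal. Then $\|v_j\|\|\p_nv_j\|\geq1$, and
\[
-\frac d{dt}\log\det E(t)=\sum_{j\leq N}\big(\|\nabla'v_j\|^2+\|\p_nv_j\|^2\big)\geq2\sum_{j\leq N}\frac{\|\nabla'v_j\|}{\|v_j\|}\geq2\sum_{j\leq N}\omega_j(t).
\]
Here $\omega_j(t)^2$ are the eigenvalues of the operator $T$ associated with the form $\|\nabla'\varphi\|^2$. For $t\in I$ we restrict this form to the functions which are constant on $D'$. The last step uses $\|T^{1/2}\varphi\|\geq\langle T^{1/2}\varphi,\varphi\rangle$ for unit vectors, and Ky Fan's minimum principle.

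Weyl's law holds for bounded measurable coefficients \cite{BS72}. On a cube $P\subset\R^{n-1}$, the number of Neumann eigenvalues of $-\di\gamma\nabla\varphi=\omega^2\gamma\varphi$ with $\omega\leq r$ is $(c_n+o(1))|P|r^{n-1}$, with the Euclidean constant $c_n$. Divide the torus into cubes congruent to $D'$ and use Neumann bracketing. This shows that $\liminf_j\omega_j(t)/\omega_j$ is at least $1$ for almost every $t$, and at least $(1-|D'|)^{-1/(n-1)}$ for almost every $t\in I$. By \eqref{eq:det} and Fatou's lemma,
\[
1\geq1-|I|+|I|(1-|D'|)^{-1/(n-1)}>1,
\]
which is a contradiction.
\end{proof}

\end{document}
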